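\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\tg}{\widetilde{g}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\numberwithin{definition}{section}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\title[M\"obius Rigidity and Stability]{Local M\"obius Rigidity and Stability Estimates on Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

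\begin{abstract}
We study the cross ratio at infinity of simply connected, negatively curved manifolds with bounded geometry. We show that it determines the metric locally, with a H\"older stability estimate, in all dimensions and without any group action or decay at infinity. It follows that a M\"obius map between the boundaries of two such manifolds extends to an isometry when one of them is sufficiently pinched.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about recovering a complete, simply connected manifold $(M,g)$ of pinched negative curvature from its cross ratio
\begin{equation}\label{eq:cr}
[\xi,\xi',\eta,\eta']_g=\lim\big(d(a,c)+d(a',c')-d(a,c')-d(a',c)\big).
\end{equation}
Here $\xi,\xi',\eta,\eta'$ are distinct points of the boundary at infinity $\p M$, and $a,a',c,c'\in M$ converge to them. We will show that a uniformly small perturbation of $g$, which need not decay, changes the cross ratio unless it comes from a diffeomorphism, and we will make this quantitative.

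A homeomorphism between two boundaries which preserves \eqref{eq:cr} is called \textit{M\"obius}. The \textit{M\"obius rigidity problem} asks whether every such map is induced by an isometry (see \cite{Bi15}, \cite{Bi18a}). For universal covers of closed manifolds, the cross ratio and the marked length spectrum carry the same information \cite{Ot92}. Thus the equivariant case of the problem is the conjecture of Burns and Katok \cite{BK85}. That conjecture holds for surfaces (\cite{Ot90}, \cite{Cr90}), when one metric is locally symmetric (\cite{Ha99}, \cite{BCG95}), and when the two metrics are close (\cite{GL19}, \cite{GKL22}).

Less is known without a group. Bourdon \cite{Bo96} solved the problem when one manifold is a rank one symmetric space with maximal curvature $-1$ and the other has curvature at most $-1$. For curvatures in $[-b^2,-1]$, Biswas showed that a M\"obius map extends to a $(1,(1-1/b)\log 2)$-quasi-isometry which is bi-Lipschitz (\cite{Bi17a}, \cite{Bi17b}). He obtained an isometry for metrics which agree outside a compact set (\cite{Bi16}, \cite{Bi18a}), and he treated surfaces in the preprint \cite{Bi18b}. On asymptotically hyperbolic manifolds the cross ratio is determined by the renormalized boundary distance. For the latter, deformation rigidity was shown in \cite{GGSU19}, and rigidity for surfaces and within a conformal class in \cite{Le20} and \cite{HM26}. To our knowledge, in dimension three and higher even the local problem has been open for general non-decaying perturbations. The usual arguments integrate an identity over the manifold or over a quotient, and this fails here because the boundary of a large ball is as large as the ball.

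We now describe our setting. Fix $n\geq2$ and a sequence $\Lambda=(\Lambda_j)_{j\geq0}$ of positive numbers. Let $\calM(n,\Lambda)$ be the class of smooth, complete, simply connected Riemannian $n$-manifolds whose sectional curvatures and curvature tensor satisfy
\[
\sec\leq-1,\qquad |\nabla^jR|\leq\Lambda_j\quad\text{for all }j\geq0 .
\]
We write $\|f\|_{C^k}=\sup\sum_{j\leq k}|\nabla^jf|$ and denote by $C_b^k$, $k\leq\infty$, the corresponding spaces of bounded tensors. Let $(M,g)\in\calM(n,\Lambda)$ and let $\tg$ be a smooth metric with $\|\tg-g\|_{C^2}$ small. Then $\tg$ is complete with curvature at most $-1/4$, and the identity map, being bi-Lipschitz, identifies the boundaries of the two metrics. We call a quadruple in $\p M$ \textit{separated} if from some point of $M$ its members are seen at pairwise $g$-angles at least $1/2$, and we set
\[
\calD(g,\tg)=\sup_{\text{separated}}\big|[\xi,\xi',\eta,\eta']_{\tg}-[\xi,\xi',\eta,\eta']_g\big| .
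\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\theta\in(0,1/2]$ and let $k\geq(2n+4)/\theta+3$ be an integer. There exist $\e,C>0$, depending only on $n,\Lambda,\theta,k$, with the following property. If $(M,g)\in\calM(n,\Lambda)$ and $\|\tg-g\|_{C^k}\leq\e$, then there is a diffeomorphism $F$ of $M$, at bounded distance from the identity, such that
\[
\|F^*\tg-g\|_{C^1}\leq C\,\calD(g,\tg)^{1-\theta}\,\|\tg-g\|_{C^k}^{\theta}.
\]
In particular, if $g$ and $\tg$ have the same cross ratio, then $F^*\tg=g$.
\end{theorem}

For the rigidity statement one can take $k=4n+11$. Since $\e$ is uniform over the class, we also obtain results in which the two manifolds are not assumed to be close.

\begin{theorem}\label{thm:global}
There exists $\e=\e(n,\Lambda)>0$ such that the following holds. Let $M,M'\in\calM(n,\Lambda)$ and let $\fm:\p M\to\p M'$ be a M\"obius homeomorphism. Then $\fm$ is induced by an isometry in each of the following cases:
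\begin{enumerate}
\item[(a)] $\fm$ is induced by a map $G:M\to M'$ with $|d(Gx,Gx')-d(x,x')|\leq\e(1+d(x,x'))$ for all $x,x'$;
\item[(b)] the sectional curvatures of $M$ lie in $[-1-\e,-1]$;
\item[(c)] $|\nabla R|\leq\e$ on $M$, and there is a rank one symmetric space $H$ with maximal curvature $-1$ such that at each point of $M$, in some orthonormal frame, $R$ is within $\e$ of the curvature tensor of $H$.
\end{enumerate}
\end{theorem}

Part (b) replaces Biswas's quasi-isometry by an isometry when $b$ is close to $1$, and (c) extends Bourdon's theorem to a neighborhood of the symmetric spaces, in both cases under bounds on the derivatives of the curvature. There is also a consequence for quotients.

\begin{corollary}\label{cor:mls}
There exists $\e=\e(n,\Lambda)>0$ such that the following holds. Let $(M,g)\in\calM(n,\Lambda)$ and let $\Gamma$ be a discrete torsion free group of isometries with limit set $\p M$. If a metric $\tg$ on $M/\Gamma$ satisfies $\|\tg-g\|_{C^{4n+11}}\leq\e$ and has the same marked length spectrum as $g$, then the two metrics are isometric by a map homotopic to the identity.
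\end{corollary}

This covers all quotients of finite volume and many of infinite volume, such as the regular covers of a closed manifold other than the universal one. For manifolds with real hyperbolic cusps, local rigidity was shown in \cite{GBL} for rapidly decaying perturbations subject to a condition of codimension one; neither restriction is needed here. For closed manifolds the statement is due to Guillarmou and Lefeuvre \cite{GL19}, apart from the independence of $\e$ from the diameter and the injectivity radius.

Our approach comes from the work of Eptaminitakis \cite{Ep21} on the normal operator $I^*I$ of the geodesic X-ray transform on asymptotically hyperbolic manifolds. As in the compact case \cite{SU04}, that operator is elliptic, but the error left by a symbolic parametrix is not compact. In \cite{Ep21} the error is removed by passing to the \textit{model operators}, which are the limits of $I^*I$ at infinity. They live on hyperbolic space, where they are inverted by the formulas of \cite{BC91}. We use the same two steps, with two differences. First, $I^*I$ diverges on bounded tensors, so we truncate it at a time which is logarithmic in the frequency. Second, the limits at infinity can now be any manifolds in $\calM(n,\Lambda)$, and no inversion formula is available on them. It is replaced by the following Liouville theorem. Let $X$ be the generator of the geodesic flow on the unit tangent bundle $SM$. We say that a function on $SM$ has \textit{degree at most $m$} if on each fiber it is the restriction of a polynomial of degree at most $m$.

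\begin{theorem}\label{thm:liouville}
Let $(M,g)\in\calM(n,\Lambda)$ and let $f\in C_b^\infty(SM)$ have degree at most $m$. If $\psi$ is bounded and uniformly continuous on $SM$ and $X\psi=f$ along every orbit, then $\psi\in C_b^\infty(SM)$ and $\psi$ has degree at most $\max(m-1,0)$.
\end{theorem}

Let us outline the proof of Theorem \ref{thm:main}. We put $\tg$ in harmonic gauge and write $\tg=g+f$. From the Gromov products of the two metrics we build a function $\psi$ on $SM$ which is odd, Lipschitz, and solves $X\psi=f(v,v)$, all up to an error of size $\calD+\|f\|_{C^1}^2$. The normal operator then bounds the second derivatives of $f$. If the stability estimate failed, this bound would produce a nonzero solution of the linearized problem on a limit manifold, contrary to Theorem \ref{thm:liouville}. Quadratic errors are absorbed by interpolation, as in \cite{SU05} and \cite{GL19}. To prove Theorem \ref{thm:liouville} we multiply $\psi$ by an exponential weight which beats the volume growth. This introduces a large attenuation, which the Carleman estimate of Paternain and Salo \cite{PS23} is able to absorb, and it follows that $\psi$ has finite degree. A maximum principle then removes its leading terms.

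The M\"obius rigidity problem for two arbitrary metrics is not resolved here. It would also be interesting to remove the bounds on the derivatives of the curvature, and to find explicit values for our constants, which come from compactness arguments.

Section \ref{sec:flow} contains background and an estimate for oscillatory integrals along the geodesic flow. The elliptic estimate is proved in Section \ref{sec:normal} and Theorem \ref{thm:liouville} in Section \ref{sec:model}. In Section \ref{sec:stability} we combine the two and prove the remaining results. Unless we say otherwise, constants depend only on $n$, $\Lambda$, $\theta$ and the number of derivatives involved.

\section{Geodesic Flow and Oscillatory Integrals}\label{sec:flow}

In this section we recall some standard geometry and prove a non-stationary phase lemma which is uniform for large times. Throughout, $(M,g)\in\calM(n,\Lambda)$. We equip $SM$ with the Sasaki metric. We write $\varphi_t$ for the geodesic flow, $\gamma_v$ for the geodesic with initial velocity $v$, and $v_+=\gamma_v(\infty)$.

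In normal coordinates on a ball of any fixed radius, $g$ and $g^{-1}$ are uniformly bounded together with all their derivatives \cite{Ei91}. Suppose that $x_i\in M_i\in\calM(n,\Lambda)$, and identify $M_i$ with $\R^n$ by normal coordinates at $x_i$. Then a subsequence of the metrics converges in $C^\infty_{loc}$ to a metric in $\calM(n,\Lambda)$, which we call a \textit{pointed limit}. The unit tangent bundles are identified by rescaling vectors. We will use that the Arzel\`a--Ascoli theorem remains true for sequences which are equicontinuous up to an additive error tending to zero.

We refer to \cite{Bo95} for the following facts, which hold whenever $\sec\leq-a^2<0$. Let $b_\xi$ be a Busemann function at $\xi\in\p M$, so that $\nabla b_{v_+}=-v$ at the base point of $v$. Let $(\xi|\eta)_x$ be the Gromov product. Then
\begin{gather}
2(\xi|\eta)_{x'}-2(\xi|\eta)_x=b_\xi(x')-b_\xi(x)+b_\eta(x')-b_\eta(x),\label{eq:basepoint}\\
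\tfrac12[\xi,\xi',\eta,\eta']=(\xi|\eta')_x+(\xi'|\eta)_x-(\xi|\eta)_x-(\xi'|\eta')_x .\label{eq:cr_gromov}
\end{gather}
If $\xi$ and $\eta$ are seen from $x$ at the angle $\alpha$, and $\ell$ is the distance from $x$ to the geodesic joining them, then comparison with constant curvature gives
\begin{equation}\label{eq:comparison}
0\leq(\xi|\eta)_x\leq-a^{-1}\log\sin(\alpha/2),\qquad \cosh(a\ell)\leq1/\sin(\alpha/2).
\end{equation}
For $M\in\calM(n,\Lambda)$, the function $d_x(\xi,\eta)=e^{-(\xi|\eta)_x}$ is a metric on $\p M$, and $|\nabla^2b_\xi|\leq C$.

Now fix $y\in M$ and set $r=d(\cdot,y)$, $\nu=\nabla r$ and $U=\nabla^2r$. On $\{r\geq1\}$ we have $U\nu=0$, and $1\leq U\leq C$ on $\nu^\perp$. Let $\Theta(x,y)=\Theta(y,x)$ be the volume density in polar coordinates, so that $dy=\Theta(x,y)\,dt\,dv$ for $y=\gamma_v(t)$, $v\in S_xM$. Let $w(x,y)\in S_yM$ be the final velocity of the unit speed geodesic from $x$ to $y$. By the Rauch comparison theorem,
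\begin{equation}\label{eq:rauch}
|d_xw(x,y)|\leq1/\sinh d(x,y).
\end{equation}
For $f\in C_b^\infty(SM)$, let $If(x,y)$ be the integral of $f$ along that geodesic.

\begin{lemma}\label{lm:symbol}
On $\{r\geq1\}$, the covariant derivatives of each order $j\geq1$ of $r$, $\log\Theta(\cdot,y)$, $w(\cdot,y)$ and $If(\cdot,y)$ are bounded uniformly in $y$. For $If$ the bounds depend on $f$.
\end{lemma}

\begin{proof}
The bounds hold at $r=1$ by the bounds in normal coordinates. For a tensor field $S$, commuting derivatives gives
\begin{equation}\label{eq:commute}
\nabla_\nu\nabla^jS+U\star\nabla^jS=\nabla^j\nabla_\nu S+S_j .
\end{equation}
Here $U\star$ is the sum of the actions of $U$ on the $j$ derivative slots. The term $S_j$ is linear in the $\nabla^iS$ with $i<j$, and its coefficients are polynomials in $\nu$, in $R$ and its derivatives, and in the $\nabla^iU$ with $i<j$. If $S$ is scalar, it does not occur undifferentiated in $S_j$. Since $U\nu=0$, $U\geq1$ on $\nu^\perp$ and $\nabla_\nu\nu=0$, we have
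\begin{equation}\label{eq:damping}
\langle U\star\nabla^jS,\nabla^jS\rangle\geq|\nabla^jS|^2-|\nabla_\nu^jS|^2 .
\end{equation}

First take $S=U$ and assume that $\nabla^iU$ is bounded for $i<j$. The Riccati equation $\nabla_\nu U=-U^2-R(\cdot,\nu)\nu$ shows that $\nabla_\nu^jU$ is bounded. It also shows that, up to bounded terms, $\nabla^j\nabla_\nu U$ equals $-U\circ\nabla^jU-\nabla^jU\circ U$, whose inner product with $\nabla^jU$ is nonpositive. Thus \eqref{eq:commute} and \eqref{eq:damping} yield
\begin{equation}\label{eq:ode}
\p_r|\nabla^jS|^2\leq-|\nabla^jS|^2+C,
\end{equation}
and $\nabla^jU$ is bounded. This proves the claim for $r$.

Next let $S$ be $\log\Theta$, a component of $w$, or $If$. Then $\p_rS$ equals $\tr U$, $0$, or $f(-\nu)$, respectively, so it is bounded together with all its derivatives. By induction on $j\geq1$ we obtain \eqref{eq:ode} again.
\end{proof}

\begin{lemma}\label{lm:phase}
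Let $B=B(x_0,1)$, $a\in C_c^\infty(SB)$ and $\omega\in C_c^\infty((0,2))$, and let $\Phi$ be smooth and real near $\supp a$. Assume that for every $y$ with $d(x_0,y)\geq2$, the function $x\mapsto\Phi(-\nu(x))$ has gradient of length at least $c>0$ wherever $-\nu(x)\in\supp a$. Let $T\geq3$, and let $h=h_1+h_2$ be a Borel function of $(x,y)$ such that
\[
\|h_1(\cdot,y)\|_{C^j(B)}\leq H_1,\qquad \sup_B|h_2(\cdot,y)|\leq H_2\qquad\text{for }T-1\leq d(x_0,y)\leq T+3 .
\]
Then for $\lambda\geq1$
\[
\Big|\int_B\int_{S_xM}\int_\R e^{-i\lambda\Phi(v)}a(v)\,\omega(t-T)\,h(x,\gamma_v(t))\,dt\,dv\,dx\Big|\leq C(\lambda^{-j}H_1+H_2).
\]
The constant depends on $c$, on $\omega$ and on bounds for the derivatives of $a$ and $\Phi$, but not on $T$ or $x_0$.
\end{lemma}

\begin{proof}
With $y=\gamma_v(t)$ the integral becomes
\[
\int_M\Big(\int_Be^{-i\lambda\Phi(-\nu(x))}a(-\nu(x))\,\omega(r(x)-T)\,h(x,y)\,\frac{\Theta(x_0,y)}{\Theta(x,y)}\,dx\Big)\frac{dy}{\Theta(x_0,y)} .
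\]
By Lemma \ref{lm:symbol}, the phase and all factors of the amplitude other than $h$ have uniformly bounded derivatives in $x$. We integrate by parts $j$ times in the term containing $h_1$, and find that the inner integral is at most $C(\lambda^{-j}H_1+H_2)$. It vanishes outside the shell $T-1\leq d(x_0,y)\leq T+3$, which has mass $4|S^{n-1}|$ for the measure $dy/\Theta(x_0,y)$.
\end{proof}

\section{The Normal Operator}\label{sec:normal}

In this section we prove an elliptic estimate for symmetric $2$-tensors which are approximately derivatives along the flow. We identify such a tensor $f$ with the function $f(v)=f(v,v)$ on $SM$.

\begin{definition}\label{def:primitive}
Let $L,E\geq0$. A Borel function $\psi$ on $SM$ is an $(L,E)$-primitive of $f$ if
\begin{align}
&|\psi(v)+\psi(-v)|\leq E,\label{eq:P1}\\
&|\psi(v)-\psi(v')|\leq L\,d(v,v')+E\quad\text{for }d(v,v')\leq4,\label{eq:P2}\\
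&\Big|\psi(\varphi_tv)-\psi(v)-\int_0^tf(\varphi_sv)\,ds\Big|\leq E(1+t)\quad\text{for }t\geq0.\label{eq:P3}
\end{align}
\end{definition}

Since $d(v,-v)\leq\pi$, the first two conditions imply $|\psi|\leq2L+E$.

Our gauge condition is expressed by the Bianchi operator $\calB f=-\operatorname{div}f+\frac12d\tr f$. Fix $\omega\in C_c^\infty((0,1))$ with $\omega\geq0$ and $\int\omega=1$, set $\chi(t)=\int_t^\infty\omega$, and define the truncated normal operator
\[
\calN f(x)=2\int_{S_xM}\int_0^\infty v^\flat\otimes v^\flat\,\chi(t-3)\,f(\varphi_tv)\,dt\,dv .
\]
It is bounded on every $C_b^j$. Its Schwartz kernel is that of the normal operator $I^*I$ on $2$-tensors, multiplied by $\chi(d(x,y)-3)$. Balls in $M$ are simple manifolds, so by \cite{SU04} $\calN$ is a pseudodifferential operator of order $-1$. Its principal symbol at $\zeta\neq0$ is a constant multiple of
\[
f\mapsto|\zeta|^{-1}\int_{S_xM\cap\ker\zeta}f(v)\,v^\flat\otimes v^\flat\,dv .
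\]
The kernel of this map consists of the tensors $\zeta\otimes\beta+\beta\otimes\zeta$, and the symbol of $\calB$ sends such a tensor to $-i|\zeta|^2\beta$. Hence the pair $(\calN,\calB)$ has injective principal symbol and admits a local left parametrix. It follows that if $f\in C_b^1$ and $\calB f=0$, then for every $s\geq0$
\begin{equation}\label{eq:elliptic}
\|f\|_{H^s(B(x_0,1/4))}\leq C\big(\|\calN f\|_{H^{s+1}(B(x_0,1/2))}+\|f\|_{C^0}\big),
\end{equation}
the left side being finite whenever the right side is. The constant is uniform, since only the metric in normal coordinates on $B(x_0,10)$ enters the construction.

\begin{proposition}\label{prop:apriori}
Let $f\in C_b^1$ satisfy $\calB f=0$ and have an $(L,E)$-primitive.
\begin{enumerate}
\item[(a)] If $K\geq(2n+4)/\theta$ is an integer and $f\in C_b^K$, then
\[
\|f\|_{C^2}\leq C\big(\|f\|_{C^0}+L+E^{1-\theta}\|f\|_{C^K}^\theta\big).
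\]
\item[(b)] If $E=0$, then $f\in C_b^\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\omega_1(t)=\chi(t-1)-\chi(t)$, which lies in $C_c^\infty((0,2))$. For an integer $T\geq3$ we have $\chi(t-3)=\chi(t-T)-\sum_{i=3}^{T-1}\omega_1(t-i)$. By \eqref{eq:P3},
\begin{align*}
\int_0^\infty\chi(t-T)f(\varphi_tv)\,dt&=\int_\R\omega(t-T)\int_0^tf(\varphi_sv)\,ds\,dt\\
&=\int_\R\omega(t-T)\psi(\varphi_tv)\,dt-\psi(v)+O(TE).
\end{align*}
By \eqref{eq:P1}, the integral of $\psi(v)\,v^\flat\otimes v^\flat$ over $S_xM$ is $O(E)$. Therefore, up to an error $O(TE)$,
\begin{equation}\label{eq:telescope}
\tfrac12\calN f(x)=\int_{S_xM}\int_\R v^\flat\otimes v^\flat\Big(\omega(t-T)\psi(\varphi_tv)-\sum_{i=3}^{T-1}\omega_1(t-i)f(\varphi_tv)\Big)dt\,dv .
\end{equation}

We work in normal coordinates at $x_0$. Let $u$ be a component of $\calN f$, multiplied by a fixed cutoff which is supported in $B(x_0,1)$ and equals $1$ on $B(x_0,1/2)$. For $\lambda=|\zeta|\geq1$ we estimate the Fourier transform $\widehat u(\zeta)$ by applying Lemma \ref{lm:phase} to each term of \eqref{eq:telescope}, with $\Phi=x\cdot\zeta/|\zeta|$. In the terms containing $f$ we take $h=h_1=f(w(x,y))$. The tensor is evaluated at the fixed point $y$, so Lemma \ref{lm:symbol} gives $H_1\leq C\|f\|_{C^0}$. In the term containing $\psi$ we take $h=\psi(w(x,y))$ and $h_1=\psi(w(x_0,y))$. Then $H_1\leq2L+E$, and $H_2\leq CLe^{-T}+E$ by \eqref{eq:rauch} and \eqref{eq:P2}. Hence for every $j$
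\[
|\widehat u(\zeta)|\leq C\big(T\lambda^{-j}\|f\|_{C^0}+(\lambda^{-j}+e^{-T})L+TE\big).
\]
Choosing $T=3+\lceil j\log\lambda\rceil\leq C\lambda$, we obtain
\begin{equation}\label{eq:fourier}
|\widehat u(\zeta)|\leq C\lambda^{1-j}(\|f\|_{C^0}+L)+C\lambda E .
\end{equation}
For $|\zeta|\leq1$ we simply have $|\widehat u(\zeta)|\leq C\|f\|_{C^0}$. If $E=0$, then all Sobolev norms of $u$ are bounded independently of $x_0$, and (b) follows from \eqref{eq:elliptic}.

If $f\in C_b^K$, we also have $|\widehat u(\zeta)|\leq C\lambda^{-K}\|f\|_{C^K}$. Thus in \eqref{eq:fourier} we may replace $\lambda E$ by
\[
\min\big(\lambda E,\lambda^{-K}\|f\|_{C^K}\big)\leq\lambda^{1-\theta K}E^{1-\theta}\|f\|_{C^K}^\theta .
\]
With $j=2n+4$, we find that $|\widehat u(\zeta)|$ is at most $(1+|\zeta|)^{-2n-3}$ times the right side of (a). This bounds $u$ in $H^{n+3}$. Now (a) follows from \eqref{eq:elliptic} with $s=n+2$ and the Sobolev embedding theorem.
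\end{proof}

\section{The Model Problem}\label{sec:model}

This section is devoted to Theorem \ref{thm:liouville}, and $\psi$ and $f$ are as in its statement. Constants may depend on them. We begin with a uniform version of the regularity theorem of \cite{LMM86}, using the Fourier transform as in \cite{HK90}.

\begin{lemma}\label{lm:smooth}
We have $\psi\in C_b^\infty(SM)$.
\end{lemma}

\begin{proof}
Fix $v_0\in S_{x_0}M$ and coordinates $z$ on $SM$ near $v_0$, chosen with bounds independent of $v_0$. Let $a$ be a cutoff supported within a small distance $\rho$ of $v_0$. It suffices to show that for each $j$
\begin{equation}\label{eq:decay}
\Big|\int_{SM}e^{-i\lambda\Phi}a\,\psi\Big|\leq C\lambda^{-j},\qquad\Phi=\zeta\cdot z,\quad|\zeta|=1,\quad\lambda\geq1,
\end{equation}
with $\rho$ and $C$ independent of $v_0$ and $\zeta$.

Let $p\in T_xM$ and $q\in v^\perp$ be the horizontal and vertical gradients of $\Phi$ at $v\in S_xM$, so that $c\leq|p|+|q|\leq C$. Composition with the flip $v\mapsto-v$ changes the sign of $\langle p,q\rangle$, and $\psi(-v)$ satisfies the hypotheses of the theorem with right side $-f(-v)$. Hence we may assume that $\langle p,q\rangle\leq0$ at $v_0$, and then $\langle p,q\rangle\leq C\rho$ on $\supp a$. The gradient of $x\mapsto\Phi(-\nu(x))$ is $p-Uq$, and
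\[
|q|^2\leq\langle Uq,q\rangle\leq C|p-Uq|+C\rho,\qquad|p|\leq|p-Uq|+C|q| .
\]
If $\rho$ is small, these inequalities bound $|p-Uq|$ from below, so Lemma \ref{lm:phase} applies.

We use it with the function $\omega$ of Section \ref{sec:normal} and with $h(x,y)=\psi(-\nu(x))$. The resulting integral is the one in \eqref{eq:decay}, for every $T$. Since $X\psi=f$, we have $h(x,y)=\psi(w(x,y))-If(x,y)$. Thus $h=h_1+h_2$, where
\[
h_1=h(x_0,y)-If(x,y)+If(x_0,y),\qquad h_2=\psi(w(x,y))-\psi(w(x_0,y)).
\]
By Lemma \ref{lm:symbol}, $H_1$ is bounded independently of $T$. By \eqref{eq:rauch} and uniform continuity, $H_2\to0$ as $T\to\infty$. This proves \eqref{eq:decay}.
\end{proof}

Next we recall some facts from \cite[Section 3]{PSU15}. A smooth function on $SM$ has an expansion $u=\sum_{l\geq0}u_l$, where $u_l$ is a spherical harmonic of degree $l$ on each fiber. One has $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. For compactly supported $u$, the Pestov identity applied to $u_l$ reads, in terms of $L^2(SM)$ norms,
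\[
(2l+n-3)\|X_-u_l\|^2+\|\nabla^{\mathrm h}u_l\|^2-\big(R(\nabla^{\mathrm v}u_l,v)v,\nabla^{\mathrm v}u_l\big)=(2l+n-1)\|X_+u_l\|^2 .
\]
Here $\nabla^{\mathrm v}$ is the vertical gradient and $\nabla^{\mathrm h}$ is the part of the horizontal gradient orthogonal to $v$. Since $\sec\leq-1$, the curvature term, with its sign, is at least $\|\nabla^{\mathrm v}u_l\|^2=l(l+n-2)\|u_l\|^2$. It follows that for $l\geq1$
\begin{equation}\label{eq:pestov}
\Big(1-\frac1l\Big)\|X_-u_l\|^2+\frac l3\|u_l\|^2\leq\|X_+u_l\|^2 .
\end{equation}
By using cutoffs on $M$, one extends \eqref{eq:pestov} to smooth $u$ with $u_l,Xu_l\in L^2$.

Fix $o\in M$ and write $\langle x\rangle=(1+d(o,x)^2)^{1/2}$. This function has gradient of length at most $1$ and bounded Hessian. In the next proof, \eqref{eq:carleman} is a form of the Carleman estimate of \cite{PS23}, and its use to absorb an attenuation is also taken from there (see \cite{GPSU16} for an earlier result of this kind).

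\begin{lemma}\label{lm:finite}
There exists $l_0$ such that $\psi_l=0$ for all $l\geq l_0$.
\end{lemma}

\begin{proof}
The volume of balls grows at most exponentially, so we can choose $s\geq1$ with $e^{-s\langle x\rangle}\in L^2(M)$. The function $u=e^{-s\langle x\rangle}\psi$ satisfies
\[
Xu=e^{-s\langle x\rangle}f+Au,\qquad A=-sX\langle x\rangle .
\]
Since $A$ is linear in $v$ and $|A|\leq s$, we have
\begin{equation}\label{eq:attenuation}
\|(Xu)_{l+1}\|^2\leq2s^2\big(\|u_l\|^2+\|u_{l+2}\|^2\big),\qquad l\geq m .
\end{equation}
The projection $u\mapsto u_l$ commutes with horizontal lifts of vector fields on $M$. Hence Lemma \ref{lm:smooth} implies that $\|u_l\|$ and $\|Xu_l\|$ decay faster than any power of $l$, and all the sums below converge.

Let $\tau=25s^2$ and let $l_0\geq\max(\tau,m)$ be an integer. From $X_+u_l=(Xu)_{l+1}-X_-u_{l+2}$ we obtain, for $l\geq l_0$,
\[
\|X_+u_l\|^2\leq\Big(1+\frac\tau l\Big)\|X_-u_{l+2}\|^2+\frac{2l}\tau\|(Xu)_{l+1}\|^2 .
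\]
We insert this in \eqref{eq:pestov}, multiply by $l^\tau$ and sum over $l\geq l_0$. The terms containing $X_-$ on the right are dominated by those on the left, because
\[
l^\tau\Big(1+\frac\tau l\Big)\leq(l+1)^\tau\leq(l+2)^\tau\Big(1-\frac1{l+2}\Big).
\]
We are left with
\begin{equation}\label{eq:carleman}
\sum_{l\geq l_0}l^{\tau+1}\|u_l\|^2\leq\frac6\tau\sum_{l\geq l_0}l^{\tau+1}\|(Xu)_{l+1}\|^2 .
\end{equation}
By \eqref{eq:attenuation}, the right side is at most $24s^2/\tau=24/25$ times the left side. Thus both vanish.
\end{proof}

Solutions of $X_+u_l=0$ correspond to trace-free conformal Killing tensors. On closed negatively curved manifolds these vanish by an integral identity \cite{DS11}. For bounded tensors on $M$ we need a pointwise argument.

\begin{lemma}\label{lm:ckt}
Let $l\geq1$. If $u=u_l$ is smooth and bounded and $X_+u=0$, then $u=0$.
\end{lemma}

\begin{proof}
Let $P$ be the trace-free symmetric $l$-tensor with $P(v,\dots,v)=u(v)$, extended complex multilinearly. It is bounded. The equation $X_+u=0$ says that the polynomial $(\nabla_vP)(v,\dots,v)$ is divisible by $|v|^2$, so it vanishes on complex null vectors. On the bundle of all orthonormal frames $(e_1,\dots,e_n)$, define
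\[
p=P(z,\dots,z),\qquad z=e_1+ie_2 .
\]
If $Y_1,Y_2$ are the standard horizontal vector fields corresponding to $e_1,e_2$, then
\begin{equation}\label{eq:dbar}
(Y_1+iY_2)p=0 .
\end{equation}

Suppose that $P\neq0$. A nonzero harmonic polynomial is not divisible by $|v|^2$, so it does not vanish on the whole null cone, and therefore $p\not\equiv0$. For $\kappa>0$, the function $\log|p|-\kappa\langle x\rangle$ then attains its maximum at some frame, and we compute at that frame. Rotating it in the planes $(e_1,e_j)$ and $(e_2,e_j)$ shows that the real and imaginary parts of $P(e_j,z,\dots,z)/p$ vanish for $j\geq3$. Let $\sigma\leq-1$ be the sectional curvature of the plane $(e_1,e_2)$. Then $R(e_1,e_2)z=i\sigma z$ modulo the span of $e_3,\dots,e_n$, so the Ricci identity gives
\[
[Y_1,Y_2]p=-l\,P(R(e_1,e_2)z,z,\dots,z)=-il\sigma p .
\]
We have $Y_1^2+Y_2^2=(Y_1-iY_2)(Y_1+iY_2)-i[Y_1,Y_2]$. Applying this to a local branch of $\log p$, using \eqref{eq:dbar} and taking real parts, we find
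\[
(Y_1^2+Y_2^2)\log|p|=-l\sigma\geq1 .
\]
On the other hand, at the maximum the left side is at most $\kappa(Y_1^2+Y_2^2)\langle x\rangle\leq C\kappa$. This is a contradiction for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
By Lemmas \ref{lm:smooth} and \ref{lm:finite}, $\psi$ lies in $C_b^\infty$ and has finite degree. Suppose that its highest nonzero component $\psi_l$ has $l\geq\max(m,1)$. Then $X_+\psi_l=f_{l+1}=0$, contrary to Lemma \ref{lm:ckt}.
\end{proof}

\section{Stability Estimates and Rigidity}\label{sec:stability}

In this section we first remove the lower order terms from Proposition \ref{prop:apriori}, and then pass to the nonlinear problem. For a vector field $V$, identified with a $1$-form, one has $\calB(\mathcal L_Vg)=JV$, where $J=\nabla^*\nabla-\Ric$. Since $\Ric\leq-g$, we have $\frac12\Delta|V|^2\geq|V|^2-|JV||V|$. If $V$ is bounded, we evaluate this at a maximum of $|V|^2-\kappa\langle x\rangle$ and let $\kappa\to0$, which gives
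\begin{equation}\label{eq:max}
\|V\|_{C^0}\leq\|JV\|_{C^0}.
\end{equation}
From now on we set $K=k-3$, so that $K\geq(2n+4)/\theta$.

\begin{proposition}\label{prop:linear}
For every $L_0>0$ there exists $C$ with the following property. If $(M,g)\in\calM(n,\Lambda)$, and $f\in C_b^K$ satisfies $\calB f=0$ and has an $(L_0\|f\|_{C^1},E)$-primitive, then
\[
\|f\|_{C^1}\leq CE^{1-\theta}\|f\|_{C^K}^\theta .
\]
\end{proposition}

\begin{proof}
If not, then by homogeneity there are $M_i\in\calM(n,\Lambda)$ and tensors $f_i$ with $(L_0,E_i)$-primitives $\psi_i$ such that
\[
\calB f_i=0,\qquad\|f_i\|_{C^1}=1,\qquad E_i^{1-\theta}\|f_i\|_{C^K}^\theta\to0 .
\]
In particular $E_i\to0$. By Proposition \ref{prop:apriori}(a), the $f_i$ are bounded in $C^2$. Choose points $x_i$ where $|f_i|+|\nabla f_i|\geq1/2$, and pass to a pointed limit $(M,g)$ of $(M_i,x_i)$. Along a subsequence, $f_i$ converges in $C^1_{loc}$ to a nonzero $f\in C_b^1$ with $\calB f=0$. By \eqref{eq:P2} we may also assume that $\psi_i$ converges locally uniformly, and the limit $\psi$ is an $(L_0,0)$-primitive of $f$. Thus $\psi$ is odd, bounded and Lipschitz, and $X\psi=f$.

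By Proposition \ref{prop:apriori}(b), $f\in C_b^\infty$. Theorem \ref{thm:liouville} shows that $\psi$ has degree at most $1$. Being odd, it equals $\langle V,v\rangle$ for a smooth bounded vector field $V$. Then $f=\frac12\mathcal L_Vg$ and $JV=2\calB f=0$. By \eqref{eq:max} we have $V=0$, so $f=0$, a contradiction.
\end{proof}

We use the harmonic map gauge, as in \cite{GL91}.

\begin{lemma}\label{lm:gauge}
If $\mu=\|\tg-g\|_{C^k}$ is sufficiently small, then there is a diffeomorphism $F$ at bounded distance from the identity such that $f=F^*\tg-g$ satisfies $\calB f=0$ and $\|f\|_{C^K}\leq C\mu$.
\end{lemma}

\begin{proof}
The operator $J$ is an isomorphism $C_b^{K+1,1/2}\to C_b^{K-1,1/2}$ of uniform H\"older spaces, with uniformly bounded inverse. Indeed, it is injective by \eqref{eq:max}. The Dirichlet problem for $J$ on a ball is solvable and obeys the same bound, and interior Schauder estimates allow us to let the radius tend to infinity.

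For a small vector field $V$ set $F_V(x)=\exp_xV(x)$. Let $\mathcal T(V)$ be the tension field of $F_V:(M,g)\to(M,\tg)$, brought back to $x$ by $g$-parallel transport. In coordinates this is a smooth expression in the $2$-jet of $V$ and in the Christoffel symbols of $\tg$ at $F_V(x)$. These differ from the Christoffel symbols of $g$ by $O(\mu)$ in $C^{K+2}$. Hence $\mathcal T$ is a $C^1$ map between the above spaces near $0$, with
\[
\mathcal T(0)=O(\mu),\qquad D\mathcal T(V)=-J+O\big(\mu+\|V\|_{C^{K+1,1/2}}\big).
\]
The contraction principle gives a zero $V$ of $\mathcal T$ of norm $O(\mu)$. The map $F=F_V$ is harmonic, hence smooth, and $\|F^*\tg-g\|_{C^K}\leq C\mu$. It is a proper local diffeomorphism of a simply connected manifold, so it is a diffeomorphism. Finally, the identity map $(M,g)\to(M,g+f)$ is harmonic. Its tension field, lowered by $g+f$, is exactly $-\calB f$.
\end{proof}

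The cross ratio enters through the next lemma.

\begin{lemma}\label{lm:primitive}
Let $\tg=g+f$ with $\|f\|_{C^2}$ sufficiently small, and write $\delta=\|f\|_{C^1}$ and $\calD=\calD(g,\tg)$. If $\calD<\infty$, then $f$ has a $(C\delta,C(\calD+\delta^2))$-primitive.
\end{lemma}

\begin{proof}
Objects belonging to $\tg$ carry a tilde. We first show that $\beta_\xi=\widetilde b_\xi-b_\xi$ satisfies
\begin{equation}\label{eq:beta}
|d\beta_\xi|\leq C\delta,\qquad-2\,d\beta_{v_+}(v)=f(v)+O(\delta^2).
\end{equation}
Let $\sigma$ be the $\tg$-geodesic ray from $x$ to $\xi$, parametrized by $g$-arclength. Its geodesic curvature for $g$ is at most $\kappa=C\delta<1$. Fix $T$ and run along $\sigma$ backwards from $\sigma(T)$. Let $\alpha$ be the angle between the velocity and the gradient of $d(\sigma(T),\cdot)$. Initially $\alpha=0$, and the Hessian comparison theorem gives $(\cos\alpha)'\geq\sin^2\alpha-\kappa\sin\alpha$. Hence $\alpha\leq\arcsin\kappa$ all the way to $x$. Letting $T\to\infty$, we see that the rays from $x$ to $\xi$ for the two metrics make an angle $O(\delta)$. This is the first part of \eqref{eq:beta}. The second part follows from it and the eikonal equation at the base point of $v$:
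\[
1=|{-v^\flat}+d\beta_{v_+}|^2_{\tg}=1-2\,d\beta_{v_+}(v)-f(v)+O(\delta^2).
\]

Set $D_x(\xi,\eta)=2\widetilde{(\xi|\eta)}_x-2(\xi|\eta)_x$, and for distinct $\xi,p,q\in\p M$ define
\begin{equation}\label{eq:u}
u_x(\xi;p,q)=\tfrac12\big(D_x(\xi,p)+D_x(\xi,q)-D_x(p,q)\big).
\end{equation}
By \eqref{eq:basepoint}, $u_x(\xi;p,q)-\beta_\xi(x)$ does not depend on $x$. Call $(p,q)$ \textit{admissible} for $(x,\xi)$ if $\xi,p,q$ are seen from $x$ at pairwise angles at least $1/2$. We claim that two admissible pairs give values of $u_x(\xi;\cdot,\cdot)$ within $2\calD$ of each other. By \eqref{eq:cr_gromov}, replacing $p$ by $p'$ changes the value by at most $\calD/2$ when $\xi,p,p',q$ is separated. Six caps of radius $1/2$ do not cover a great circle. Hence we can choose two new points at angles at least $1/2$ from each other and from the five given ones. Four replacements through the new pair prove the claim.

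For $v\in S_xM$ choose a unit vector $e\perp v$, in a Borel way, and define
\[
\psi(v)=-2u_x\big(v_+;e_+,(-e)_+\big).
\]
Since Busemann functions have bounded Hessian, the pair used here remains admissible for $(x',v_+)$ when $d(x,x')\leq c$. We subdivide the segment between two base points into steps of this size. It follows that if $v\in S_xM$ and $v'\in S_{x'}M$ have the same endpoint $\xi$, then
\begin{equation}\label{eq:leaf}
\psi(v')-\psi(v)=-2\big(\beta_\xi(x')-\beta_\xi(x)\big)+O\big(\calD(1+d(x,x'))\big).
\end{equation}
Together with \eqref{eq:beta} this gives \eqref{eq:P3}.

Next let $\xi=v_+$ and $\eta=(-v)_+$. We have $u_x(\xi;\eta,e_+)+u_x(\eta;\xi,e_+)=D_x(\xi,\eta)$, and both pairs are admissible. Moreover $(\xi|\eta)_x=0$, while the $\tg$-angle between $\xi$ and $\eta$ at $x$ is $\pi-O(\delta)$. By \eqref{eq:comparison}, $D_x(\xi,\eta)=O(\delta^2)$. This gives \eqref{eq:P1}.

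To prove \eqref{eq:P2}, suppose first that $v,v'\in S_xM$ make an angle $\alpha\leq\pi/2$. By \eqref{eq:comparison}, the geodesic from $(-v')_+$ to $v_+$ has a unit tangent vector $v''$ based within distance $C\alpha$ of $x$. By \eqref{eq:leaf}, \eqref{eq:beta} and \eqref{eq:P1}, consecutive terms of the sequence
\[
\psi(v),\quad\psi(v''),\quad-\psi(-v''),\quad-\psi(-v'),\quad\psi(v')
\]
differ by $O(\delta\alpha+\calD+\delta^2)$. Larger angles are handled in two steps. Finally, if $v'$ is based at another point, we use \eqref{eq:leaf} to replace it by the vector in $S_xM$ with the same endpoint. That vector makes an angle at most $Cd(v,v')$ with $v$, again because $|\nabla^2b_\xi|\leq C$.
\end{proof}

We are ready to prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$, $f$ and $\mu$ be as in Lemma \ref{lm:gauge}, and let $\delta=\|f\|_{C^1}$. We may assume that $\delta\leq1$ and that $\calD=\calD(g,\tg)$ is finite. Since $F$ is at bounded distance from the identity, it acts trivially on $\p M$. Hence $F^*\tg$ and $\tg$ have the same cross ratio. Lemma \ref{lm:primitive} and Proposition \ref{prop:linear} now yield
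\[
\delta\leq C(\calD+\delta^2)^{1-\theta}\mu^\theta\leq C\calD^{1-\theta}\mu^\theta+C\e^\theta\delta,
\]
where we used $2(1-\theta)\geq1$. For small $\e$ the last term can be absorbed on the left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
It suffices to consider a sequence $\fm_i:\p M_i\to\p M_i'$ which satisfies one of the hypotheses with $\e_i\to0$, and to show that $\fm_i$ is induced by an isometry for large $i$.

Assume (a), with maps $G_i$. After making $G_i$ constant on the cells of a fine Borel partition, we may assume that it is Borel. We smooth it by the method of \cite{Ka77}. Let $\mu_x$ be the image under $\exp_x$ of a fixed smooth radial probability measure supported in the unit ball. Its center of mass is $x$. Let $F_i(x)$ be the point of $M_i'$ which minimizes
\[
y\mapsto\int d(y,G_i(z))^2\,d\mu_x(z).
\]
This function is smooth in $(x,y)$, with uniformly bounded derivatives when $d(y,G_ix)\leq4$, and its Hessian in $y$ is at least $2$. Hence $d(F_i,G_i)\leq3$, and $F_i$ is smooth with uniformly bounded derivatives of all orders.

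Given any points $x_i$, pass to pointed limits of $(M_i,x_i)$ and $(M_i',G_ix_i)$. A subsequence of $G_i$ converges locally uniformly to a distance preserving map, which is an isometry because the limits are complete and of the same dimension. The $F_i$ converge to the same map, and they do so in $C^\infty_{loc}$. As the $x_i$ were arbitrary, $\|F_i^*g_i'-g_i\|_{C^{4n+11}}\to0$. For large $i$ the metric $F_i^*g_i'$ is complete, so $F_i$ is a covering and thus a diffeomorphism. It induces $\fm_i$, so $F_i^*g_i'$ and $g_i$ have the same cross ratio. Theorem \ref{thm:main} gives the required isometry.

We now reduce (b) and (c) to (a), using the conformal derivative of a M\"obius map $\fm$ as in \cite{Bi15}. For $x\in M$ and $y\in M'$, apply formula \eqref{eq:u} to the function $2(\fm\xi|\fm\eta)_y-2(\xi|\eta)_x$. The result $c_{x,y}(\xi)$ is independent of $p$ and $q$, and
\[
d_y(\fm\xi,\fm\eta)^2=e^{-c_{x,y}(\xi)-c_{x,y}(\eta)}d_x(\xi,\eta)^2 .
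\]
By \eqref{eq:basepoint}, $c_{x,y}(\xi)-b_{\fm\xi}(y)+b_\xi(x)$ is independent of $(x,y)$. Since $d(x,x')=\sup_\xi|b_\xi(x)-b_\xi(x')|$, it follows that
\begin{equation}\label{eq:rough}
|d(y,y')-d(x,x')|\leq\|c_{x,y}\|_\infty+\|c_{x',y'}\|_\infty .
\end{equation}
For each $x$ there exists $y$ with $\|c_{x,y}\|_\infty\leq\log4$. To see this, let $\xi,\eta$ be the ends of a geodesic through $x$, and choose $y$ on the geodesic from $\fm\xi$ to $\fm\eta$ so that $c_{x,y}(\xi)=0$. Then also $c_{x,y}(\eta)=0$. Hence $e^{-c_{x,y}(\zeta)/2}$ is the ratio of $d_y(\fm\zeta,\fm\xi)+d_y(\fm\zeta,\fm\eta)$ to $d_x(\zeta,\xi)+d_x(\zeta,\eta)$, and both sums lie in $[1,2]$.

We claim that $\sup_x\inf_y\|c_{x,y}\|_\infty\to0$ along our sequence. Take any $x_i\in M_i$, choose $y_i$ as above, and pass to pointed limits $(M,x)$ and $(M',y)$. By (b) or (c), $M$ is a rank one symmetric space with maximal curvature $-1$. Identify each boundary with the unit sphere at the base point. With $\ell_t=d(\gamma_v(t),\gamma_{v'}(t))$, comparison and the triangle inequality give
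\[
\frac{\sinh(\ell_t/2)}{\sinh t}\leq d_x(v_+,v'_+)\leq e^{\ell_t/2-t},
\]
and the two bounds differ by at most $e^{-t}$. Therefore $d_{x_i}\to d_x$ and $d_{y_i}\to d_y$ uniformly. Likewise, the Busemann functions normalized at the base points converge uniformly in $\xi$ on bounded sets, because the limits which define them converge at a uniform rate. The maps $\fm_i$ are $4$-bi-Lipschitz for $d_{x_i}$ and $d_{y_i}$, so a subsequence converges uniformly to a M\"obius homeomorphism $\p M\to\p M'$.

Bourdon's theorem \cite{Bo96} states that a M\"obius embedding of the boundary of such a symmetric space into the boundary of a CAT$(-1)$ space is induced by an isometric embedding. Hence $c_{x,y'}=0$ for some $y'\in M'$. Let $y_i'\to y'$. Formula \eqref{eq:u}, with admissible pairs, shows that $c_{x_i,y_i}\to c_{x,y}$ uniformly. The convergence of Busemann functions then gives $\|c_{x_i,y_i'}\|_\infty\to0$, which proves the claim.

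We can thus choose maps $G_i$ with $\sup_x\|c_{x,G_ix}\|_\infty\to0$. By \eqref{eq:rough}, they satisfy the inequality in (a) with constants tending to zero. If $x\to\xi$ along a ray, then $b_{\fm_i\xi}(G_ix)=b_\xi(x)+O(1)\to-\infty$, so $G_ix\to\fm_i\xi$. Hence $G_i$ induces $\fm_i$, and case (a) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mls}]
Lift $\tg$ to $M$. By assumption, the translation lengths $\ell(\gamma)$, $\gamma\in\Gamma$, are the same for both metrics. For hyperbolic isometries $\alpha,\beta$ with four distinct repelling and attracting fixed points $\alpha_\mp$, $\beta_\mp$, Otal's formula (\cite{Ot92}, see also \cite{Bi15}) reads
\[
[\alpha_-,\beta_-,\beta_+,\alpha_+]=\lim_{j\to\infty}\big(\ell(\alpha^j\beta^j)-\ell(\alpha^j)-\ell(\beta^j)\big).
\]
Since the limit set is $\p M$, the pairs $(\alpha_-,\alpha_+)$ with $\alpha\in\Gamma$ hyperbolic are dense in $\p M\times\p M$ \cite{Eb72}. By continuity, $g$ and $\tg$ have the same cross ratio. Theorem \ref{thm:main} provides an isometry $F:(M,g)\to(M,\tg)$ at bounded distance from the identity. For $\gamma\in\Gamma$, the map $F^{-1}\gamma^{-1}F\gamma$ is an isometry of $g$ which fixes $\p M$ pointwise, so it is the identity. Thus $F$, together with its geodesic homotopy to the identity, descends to $M/\Gamma$.
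\end{proof}

\begin{thebibliography}{GGSU19}

\bibitem[BC91]{BC91} C. A. Berenstein and E. Casadio Tarabusi, Inversion formulas for the $k$-dimensional Radon transform in real hyperbolic spaces, \textit{Duke Math. J.} 62 (1991).

\bibitem[BCG95]{BCG95} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \textit{Geom. Funct. Anal.} 5 (1995).

\bibitem[Bi15]{Bi15} K. Biswas, On Moebius and conformal maps between boundaries of CAT$(-1)$ spaces, \textit{Ann. Inst. Fourier} 65 (2015).

\bibitem[Bi16]{Bi16} K. Biswas, Local and infinitesimal rigidity of simply connected negatively curved manifolds, \textit{Ann. Inst. Fourier} 66 (2016).

\bibitem[Bi17a]{Bi17a} K. Biswas, Circumcenter extension of Moebius maps to CAT$(-1)$ spaces, arXiv:1709.09110.

\bibitem[Bi17b]{Bi17b} K. Biswas, Hyperbolic $p$-barycenters, circumcenters, and Moebius maps, arXiv:1711.02559.

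\bibitem[Bi18a]{Bi18a} K. Biswas, Moebius rigidity for compact deformations of negatively curved manifolds, arXiv:1812.04888.

\bibitem[Bi18b]{Bi18b} K. Biswas, Moebius rigidity for simply connected, negatively curved surfaces, arXiv:1812.11724.

\bibitem[Bo95]{Bo95} M. Bourdon, Structure conforme au bord et flot g\'eod\'esique d'un CAT$(-1)$-espace, \textit{Enseign. Math.} 41 (1995).

\bibitem[Bo96]{Bo96} M. Bourdon, Sur le birapport au bord des CAT$(-1)$-espaces, \textit{Publ. Math. IH\'ES} 83 (1996).

\bibitem[BK85]{BK85} K. Burns and A. Katok, Manifolds with non-positive curvature, \textit{Ergodic Theory Dynam. Systems} 5 (1985).

\bibitem[Cr90]{Cr90} C. B. Croke, Rigidity for surfaces of non-positive curvature, \textit{Comment. Math. Helv.} 65 (1990).

\bibitem[DS11]{DS11} N. S. Dairbekov and V. A. Sharafutdinov, On conformal Killing symmetric tensor fields on Riemannian manifolds, \textit{Siberian Adv. Math.} 21 (2011).

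\bibitem[Eb72]{Eb72} P. Eberlein, Geodesic flows on negatively curved manifolds I, \textit{Ann. of Math.} 95 (1972).

\bibitem[Ei91]{Ei91} J. Eichhorn, The boundedness of connection coefficients and their derivatives, \textit{Math. Nachr.} 152 (1991).

\bibitem[Ep21]{Ep21} N. Eptaminitakis, Stability estimates for the X-ray transform on simple asymptotically hyperbolic manifolds, arXiv:2104.01674.

\bibitem[GGSU19]{GGSU19} C. R. Graham, C. Guillarmou, P. Stefanov and G. Uhlmann, X-ray transform and boundary rigidity for asymptotically hyperbolic manifolds, \textit{Ann. Inst. Fourier} 69 (2019).

\bibitem[GL91]{GL91} C. R. Graham and J. M. Lee, Einstein metrics with prescribed conformal infinity on the ball, \textit{Adv. Math.} 87 (1991).

\bibitem[GBL19]{GBL} Y. Guedes Bonthonneau and T. Lefeuvre, Local rigidity of manifolds with hyperbolic cusps II. Nonlinear theory, arXiv:1910.02154.

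\bibitem[GKL22]{GKL22} C. Guillarmou, G. Knieper and T. Lefeuvre, Geodesic stretch, pressure metric and marked length spectrum rigidity, \textit{Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem[GL19]{GL19} C. Guillarmou and T. Lefeuvre, The marked length spectrum of Anosov manifolds, \textit{Ann. of Math.} 190 (2019).

\bibitem[GPSU16]{GPSU16} C. Guillarmou, G. P. Paternain, M. Salo and G. Uhlmann, The X-ray transform for connections in negative curvature, \textit{Comm. Math. Phys.} 343 (2016).

\bibitem[Ha99]{Ha99} U. Hamenst\"adt, Cocycles, symplectic structures and intersection, \textit{Geom. Funct. Anal.} 9 (1999).

\bibitem[HM26]{HM26} T. Humbert and S. Mu\~noz-Thon, Boundary rigidity in a fixed conformal class for asymptotically hyperbolic manifolds, arXiv:2606.25940.

\bibitem[HK90]{HK90} S. Hurder and A. Katok, Differentiability, rigidity and Godbillon--Vey classes for Anosov flows, \textit{Publ. Math. IH\'ES} 72 (1990).

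\bibitem[Ka77]{Ka77} H. Karcher, Riemannian center of mass and mollifier smoothing, \textit{Comm. Pure Appl. Math.} 30 (1977).

\bibitem[Le20]{Le20} T. Lefeuvre, Boundary rigidity of negatively-curved asymptotically hyperbolic surfaces, \textit{Comment. Math. Helv.} 95 (2020).

\bibitem[LMM86]{LMM86} R. de la Llave, J. M. Marco and R. Moriy\'on, Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation, \textit{Ann. of Math.} 123 (1986).

\bibitem[Ot90]{Ot90} J.-P. Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative, \textit{Ann. of Math.} 131 (1990).

\bibitem[Ot92]{Ot92} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, \textit{Rev. Mat. Iberoamericana} 8 (1992).

\bibitem[PS23]{PS23} G. P. Paternain and M. Salo, Carleman estimates for geodesic X-ray transforms, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 56 (2023).

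\bibitem[PSU15]{PSU15} G. P. Paternain, M. Salo and G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, \textit{Math. Ann.} 363 (2015).

\bibitem[SU04]{SU04} P. Stefanov and G. Uhlmann, Stability estimates for the X-ray transform of tensor fields and boundary rigidity, \textit{Duke Math. J.} 123 (2004).

\bibitem[SU05]{SU05} P. Stefanov and G. Uhlmann, Boundary rigidity and stability for generic simple metrics, \textit{J. Amer. Math. Soc.} 18 (2005).

\end{thebibliography}

\end{document}
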